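\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tw}{\mathrm{Tw}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\title[Stability Conditions for Toric Calabi-Yau Orbifolds]{Stability Conditions and Mirror Symmetry for Toric Calabi-Yau Orbifolds of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

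\begin{document}

\begin{abstract}
For a toric Calabi-Yau orbifold of arbitrary dimension whose polytope has an interior lattice point, we prove that the periods of the mirror hypersurface are the central charges of a family of Bridgeland stability conditions. The family is defined over the whole complement of the discriminant, and its monodromy is given by autoequivalences.
\end{abstract}

\maketitle

\section{Introduction}

Homological mirror symmetry identifies a category of coherent sheaves with a Fukaya category. The complex structure of the mirror does not appear in this statement. According to Douglas \cite{Dou02} and Bridgeland \cite[Section 7]{Bri09a}, it should define a stability condition on the category, with the periods of the holomorphic volume form as central charge. The universal cover of the moduli space of the mirror should then map to the space of stability conditions. For non-compact Calabi-Yau threefolds this is also a basic hypothesis of Kontsevich--Soibelman \cite{KS14}. The prediction is global. Periods have many zeros, and it says that the central charge of a stable object can tend to zero only where the mirror degenerates.

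Toric Calabi-Yau orbifolds are the standard testing ground. Their mirrors are hypersurfaces in algebraic tori, and the categorical side is well understood. Pascaleff--Sibilla \cite{PS19} and Bai--Fang \cite{BF22} match matrix factorizations on a toric Calabi-Yau threefold or $3$-orbifold with the Fukaya category of its mirror curve, and Gammage--Shende \cite{GS22} treat hypersurfaces of any dimension. In dimension three the periods are known to agree with the central charges of quantum cohomology \cite{FLYZ25}. For the expected monodromy action on the categories, see \cite{SV24,BHH26}.

Much less is known about the stability conditions. The prediction holds for Kleinian singularities \cite{Tho06,Bri09b}, and stability conditions are understood for small resolutions of threefolds \cite{Tod08} and for geometries governed by quadratic differentials \cite{BS15,Ike17}. Bayer--Macr\`i \cite[Theorem 4]{BM11} proved the prediction for local $\mathbb P^2$, using the Dr\'ezet--Le Potier classification of stable sheaves. Invariant loci for some other local surfaces are treated in \cite{BDG24}. In higher dimension, Li \cite{Li26} recently constructed stability conditions on projective manifolds at large volume. In this paper we prove the global statement in every dimension.

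\subsection{Main result}

Let $P\subset\mathbb R^d$, $d\ge2$, be a lattice polytope with the origin in its interior, and put $n=d+1$. A regular lattice triangulation of $P$ defines a toric Calabi-Yau $n$-orbifold $\cX$. Let $D_0(\cX)\subset D^b\mathrm{Coh}(\cX)$ consist of the complexes supported on the compact toric strata.

A Laurent polynomial $f$ on $\T=(\C^*)^d$ with Newton polytope $P$ is \emph{nondegenerate} if its restriction to each face of $P$, including $P$ itself, has no singular zero in $\T$. Let $\cM_P$ be the space of such polynomials and $\widetilde\cM_P$ its universal cover. Put $H_f=f^{-1}(0)$ and $\Omega=d\log z_1\wedge\dots\wedge d\log z_d$.

\begin{thm}\label{main}
There are a flat isomorphism $\gamma:K_0(D_0(\cX))\cong H_d(\T,H_f;\Z)$ over $\widetilde\cM_P$ and a holomorphic map
$$\sigma:\widetilde\cM_P\longrightarrow\Stab(D_0(\cX))$$
such that $\sigma_f$ has central charge
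$$Z_f(E)=\frac1{(2\pi i)^d}\int_{\gamma(E)}\Omega .$$
Each $\sigma_f$ has the support property on the full Grothendieck group. For every deck transformation $g$ there is an autoequivalence $\Phi$ with $\sigma_{gf}=\Phi\sigma_f$ for all $f$. The kernel of $d\sigma$ is the tangent space to the orbit of $\C^*\times\T$.
\end{thm}

Thus $\sigma$ is an immersion on the stringy K\"ahler moduli space $\cM_P/(\C^*\times\T)$. By Seidel's suspension theorem \cite{Sei10}, the result has the following symplectic form.

\begin{cor}
For $f\in\cM_P$, the periods of the holomorphic volume form on the Hori--Vafa mirror $\{uv=f(z)\}$ are the central charge of a stability condition on the subcategory of its Fukaya category generated by the vanishing spheres.
\end{cor}

For an affine orbifold $[\C^n/G]$, with the interior monomials as parameters, the proof uses no Floer theory and the central charge is an explicit hypergeometric series (Corollary \ref{allG}). This case includes local $\mathbb P^d$ for every $d$.

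\begin{rem}
We do not describe the stable objects in general. In particular, we do not claim that they are represented by special Lagrangians.
\end{rem}

\subsection{Proof strategy}

We use neither tilting of sheaves nor Bogomolov inequalities. The main tools are a maximum principle and a Schwarz lemma for holomorphic families of stability conditions. Together they give a Hartogs theorem: a family that exists near one line in the moduli space, and near the ends of all parallel lines, exists everywhere.

We obtain the first line by induction on the dimension. Passing from a simplex to a pyramid over it multiplies the orbifold by $\C$, up to a double quotient, and this preserves stability. When a new monomial is switched on, each singular point of the old line splits in two. We construct the stability conditions near these points by hand, and the Hartogs theorem does the rest. This settles the case of a large simplex $Q$.

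A general polytope $P$ lies in the interior of such a simplex, and $\cM_P$ appears in the boundary of the moduli space for $Q$. The vanishing cycles of $P$ generate a subcategory. We use Liouville's theorem to show that, in the limit, it splits off from all other objects of bounded mass. It therefore inherits stability conditions.

The Schwarz lemma follows Ahlfors' method. Following a stable object through its successive decays is the idea behind Denef's split flows \cite{Den00}. Stability conditions with massless objects are studied systematically in \cite{BPPW22}.

\subsection{Overview}

Section 2 collects the results we quote. Section 3 proves the analytic statements. Section 4 treats affine orbifolds, and Section 5 proves Theorem \ref{main}.

\section{Preliminaries}

We work over $\C$. The letter $C$ denotes a constant that may change from line to line. For a spherical object $S$ in an $n$-Calabi-Yau category, $\Tw_S$ is the spherical twist, so that $\Tw_SS=S[1-n]$ and $[\Tw_S^{-1}E]=[E]-\chi(E,S)[S]$.

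\subsection{Stability conditions}

Let $\cD$ be a triangulated category with $\Lambda=K_0(\cD)$ free of finite rank, and fix a norm on $\Lambda$. A stability condition $\sigma=(Z,\mathcal P)$ is always assumed to have the support property, that is, $\|E\|\le C|Z(E)|$ for semistable $E$. The \emph{factors} of an object are the stable factors of its Harder--Narasimhan (HN) factors. We write $m(E)$ for the mass and $\phi^\pm(E)$ for the extreme phases. For $s\in\Hom(\Lambda,\C)$ put
$$\|s\|=\|s\|_\sigma=\sup_{E\text{ stable}}\frac{|s(E)|}{|Z(E)|}=\sup_{E\ne0}\frac{|s(E)|}{m(E)} .$$
We use the following facts \cite{Bri07,Bri08,Bay19}.

\begin{itemize}
\item[(S1)] There is a universal $\epsilon_0>0$ such that $\sigma$ deforms uniquely over the ball $\|W-Z\|_\sigma<\epsilon_0$. Stability of a given object is an open condition.
\item[(S2)] Two stability conditions with the same central charge are equal if their slicings have distance less than $1$.
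\item[(S3)] Along a path, the one-sided rates of increase of $\log m(E)$ and $\pm\phi^\pm(E)$ are at most the largest corresponding rate among the factors of $E$. This follows from (S1) and the subadditivity of mass \cite{Ike21}. Hence, if $\int\|\dot Z\|\le K$, then phases change by at most $K$, and masses and norms by a factor of at most $e^K$. We say that the path has \emph{distortion} at most $K$. By (S1), the lift of a path of central charges continues as long as its distortion stays bounded.
\item[(S4)] Let $\cD'$ be the category of objects of $\cD$ linearized under a finite group, possibly equipped also with a nilpotent endomorphism, and let $\Phi:\cD'\to\cD$ be the forgetful functor. HN filtrations are functorial, so a stability condition fixed by the group \emph{induces} a slicing on $\cD'$, in which $E$ is semistable exactly when $\Phi E$ is \cite{Pol07,MMS09}. Along a path we have $\|\dot Z\circ\Phi\|\le\|\dot Z\|$. By (S2) and (S3), the support property on $K_0(\cD')$ holds along the whole path if it holds at one point.
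\end{itemize}

\begin{defi}
Let $U$ be a connected complex manifold and $Z:\widetilde U\to\Hom(\Lambda,\C)$ a holomorphic map. A \emph{family} over $U$ is a continuous lift $\sigma:\widetilde U\to\Stab(\cD)$ of $Z$. It is \emph{equivariant} if for each deck transformation $g$ there is an autoequivalence $\Phi$ with $\sigma\circ g=\Phi\sigma$.
\end{defi}

A family is determined by one germ, and the identity $\sigma\circ g=\Phi\sigma$ can be checked on one germ. In an equivariant family, the norm of any derivative of $Z$ is a single-valued function on $U$.

We call $Z$ \emph{regular} along a smooth divisor $\{z=0\}$ if it is locally a finite sum of terms $z^\lambda(\log z)^j$ with holomorphic coefficients. Periods of algebraic families are regular.

\subsection{Mirror hypersurfaces}

Write $f=\sum c_az^a$. A \emph{period} is an integral of $\Omega$ over a flat class $\gamma\in H_d(\T,H_f)$. We need three standard facts \cite{GKZ94,Bat93}.

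\begin{itemize}
\item[(P1)] Suppose that $H_f$ acquires nodes in $\T$ while the proper faces stay nondegenerate. Let $z$ be the critical value of $f$ at one node. The period of its thimble is $z^{d/2}$ times a unit. By the Picard--Lefschetz formula, the singular part of any period is a combination of these thimble periods, each multiplied by $\log z$ when $d$ is even.
\item[(P2)] Let $w$ be a rational convex piecewise linear function whose domains of linearity form a lattice subdivision, and put $c_a=x_aq^{w(a)}$. Suppose that $\sum x_a^0z^a$ restricts to a nondegenerate polynomial on every cell. Then $f$ is nondegenerate for small $q\ne0$ and $x$ near $x^0$. Since $\Omega$ is a logarithmic form on this toric degeneration, the periods are polynomials in $\log q$ with coefficients holomorphic in $x$ and a root of $q$. If nondegeneracy fails only in the open torus of one maximal cell, then all singular zeros of $f$ lie near the singular zeros for that cell.
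\item[(P3)] For $k\ge1$, the derivative of a period in $c_{a_1},\dots,c_{a_k}$ is a constant, depending only on $k$, times the integral of $z^{a_1+\dots+a_k}\Omega/f^k$ over the tube around $\partial\gamma$. The forms $z^a\Omega/f^k$ with $k\ge0$ and $a\in kP$ span $H^d(\T\setminus H_f)$. The tube map is injective because $H_{d+1}(\T)=0$. Hence the integrals of these forms, together with the period itself, determine $\gamma$.
\end{itemize}

\subsection{Vanishing cycles}

Let $f\in\cM_P$ be a Morse function. Choose a distinguished system of paths from $0$ to its critical values, after a small perturbation if some values coincide. The thimbles form a basis of $H_d(\T,H_f;\Z)$, and the vanishing cycles form a directed $A_\infty$-category $\cA_f$. Let $\cC_f$ be the triangulated category generated by the trivial extension $\cA_f\oplus\cA_f^\vee[-n]$.

\begin{itemize}
\item[(F1)] $\cA_f$ is invariant under deformation of the data, and Hurwitz moves act by mutations \cite{Sei08}. In $\cC_f$ these mutations are spherical twists. By the maximum principle, the subcategory on any set of vanishing cycles can be computed in a Stein subdomain of the fiber that contains them.
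\item[(F2)] Let $Y$ be the projective toric orbifold given by a regular triangulation of $\partial P$. Then $D^b\cA_f\cong D^b\mathrm{Coh}(Y)$. This is homological mirror symmetry for $Y$, which combines the skeleton computations \cite{GS22,Zho20} with \cite{GPS24a,GPS24b} and \cite{Kuw20}.
\item[(F3)] The pushforward to $K_Y$ of a full exceptional collection on $Y$ generates $D_0(K_Y)$, and its endomorphism algebra is the trivial extension \cite{Seg08}. Toric wall-crossing gives $D_0(K_Y)\cong D_0(\cX)$ \cite{CIJS15}.
\end{itemize}
Hence $\cC_f\cong D_0(\cX)$. Reversing the convention for ordering paths replaces $\cA_f$ by its opposite, which is immaterial by duality.

\section{Families of Stability Conditions}

\subsection{Two estimates}

The supremum defining $\|s\|$ need not be attained. A small penalty for mass repairs this.

\begin{lemma}\label{attain}
Let $\sigma_w$ be a family near a closed disc $D$, and let $\psi(w,\xi)$ be continuous on $D\times\Lambda_\C$ and convex in $\xi$. For $\delta>0$, the function
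$$\psi\big(w,[E]/Z_w(E)\big)-\delta\log|Z_w(E)|$$
attains its maximum on the set of pairs $(w,E)$ with $E$ semistable for $\sigma_w$. At any maximum, $E$ is stable.
\end{lemma}

\begin{proof}
The support property is uniform on $D$, so the first term is bounded and $|Z_w(E)|$ is bounded below. A maximizing sequence $(w_k,E_k)$ therefore has bounded mass. We may assume that $[E_k]$ is constant and $w_k\to w$. The $\sigma_w$-factors of the $E_k$ lie in finitely many classes, and the spread of their phases tends to zero. So $E_k$ is $\sigma_w$-semistable for large $k$, and the maximum is attained.

If $E$ is strictly semistable, then $[E]/Z(E)$ is a convex combination of the corresponding vectors of its factors. One factor has at least the same value of $\psi$ and smaller mass.
\end{proof}

\begin{prop}[Maximum principle]\label{max}
If $s_w\in\Hom(\Lambda,\C)$ is holomorphic in $w$, then $\|s_w\|_{\sigma_w}$ is subharmonic.
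\end{prop}

\begin{proof}
The function is continuous by (S3). Let $h$ be harmonic near a closed disc, and apply Lemma \ref{attain} to $\psi=|s_w(\xi)|-h(w)+\delta|w|^2$. The maximizing object stays stable nearby, and for that object the function being maximized is strictly subharmonic in $w$. So the maximum lies on the boundary. Letting $\delta\to0$ shows that $\|s_w\|-h$ takes its maximum on the boundary.
\end{proof}

\begin{prop}[Schwarz lemma]\label{schwarz}
For each $r\ge2$ there is a constant $C_r$ with the following property. Let $\sigma_w$ be a family near the closed unit disc, and suppose that
$$|Z^{(r)}(E)|\le\sum_{0\le j<r}|Z^{(j)}(E)|$$
for all $w$ and all $\sigma_w$-stable $E$. Then $\|Z'\|\le C_r$ at $w=0$.
\end{prop}

\begin{proof}
We may assume that $Z$ is not constant. Put $b(w)=1-|w|^2$ and $J_j=Z^{(j)}(E)/Z(E)$. Choose $\lambda>0$ so that
$$\psi=\sum_{j=1}^{r-1}(b/\lambda)^{2j}|J_j|^2$$
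has supremum $1$ over all semistable pairs. Then $\|Z'\|\le\lambda$ at $0$, so it suffices to bound $\lambda$. Assume $\lambda\ge1$.

Lemma \ref{attain} with small $\delta$ gives an interior point $w_0$ and a stable object $E$ for which $\frac12\le\psi\le1$ and the Laplacian of $\psi$ is at most $0$. Put $b_0=b(w_0)$, and use the variables $\omega=\lambda(w-w_0)/b_0$ and $X_j=(b_0/\lambda)^jJ_j$. Then
$$dX_j/d\omega=X_{j+1}-X_1X_j .$$
At $w_0$ the hypothesis gives $X_r=O(1/\lambda)$. The first two $\omega$-derivatives of $b/b_0$ are also $O(1/\lambda)$. The Laplacian of $\psi$ in $\omega$ is therefore
$$4\sum_{j=1}^{r-1}|X_{j+1}-X_1X_j|^2+O(1/\lambda),$$
where we may set $X_r=0$, and the implied constants depend only on $r$. The sum vanishes only if $X_j=X_1^j$ and $X_1^r=0$, that is, only at $X=0$. So it is bounded below on the shell $\frac12\le\sum|X_j|^2\le1$. This bounds $\lambda$.
\end{proof}

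After rescaling, we obtain in particular:
\begin{equation}\label{LK}
\|Z^{(r)}\|\le R^{-r}\text{ on a disc of radius }R\quad\Longrightarrow\quad\|Z'\|\le C_r/R\text{ at its center.}
\end{equation}

\begin{cor}\label{tame}
Consider a family over a ball with coordinates $(z,x)$ from which $\{z=0\}$ is removed, with $Z$ regular. For every polynomial $D$ in $z\partial_z$ and the $\partial_{x_i}$, the norm $\|DZ\|$ is bounded near the origin, uniformly on all sheets.
\end{cor}

\begin{proof}
Let $V$ be one of these vector fields. All $V^jZ$ lie in one finitely generated module over the Noetherian ring of holomorphic germs. Hence $V^rZ=\sum_{j<r}a_jV^jZ$ for some $r\ge2$ and holomorphic $a_j$. Proposition \ref{schwarz}, applied to flow discs of a fixed small radius, bounds $\|VZ\|$. By (S3) the norms are then uniformly equivalent on polydiscs of fixed radius in $(\log z,x)$. Cauchy's estimates bound the higher derivatives.
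\end{proof}

\subsection{Extension of families}

\begin{thm}\label{hartogs}
Let $B$ be a connected complex manifold, and let $\Delta(b,t)$ be a reduced monic polynomial in $t$ with coefficients holomorphic on $B$. Let $Z$ be a multivalued holomorphic map on $U=\{\Delta\ne0\}\subset B\times\C$, regular along the smooth part of $\{\Delta=0\}$. Suppose that an equivariant family exists over
$$\big(U\cap(B_0\times\C)\big)\cup\{|t|>R(b)\},$$
where $B_0\subset B$ is a ball and $R$ is a continuous bound for the roots of $\Delta$. Then it extends to an equivariant family over $U$.
\end{thm}

\begin{proof}
Let $B'\subset B$ be the connected dense open set where the roots $t_j(b)$ are simple. We first continue the family over $B'$. In local coordinates, let $\partial$ be a constant vector field on $B'$ of length at most $1$. Lagrange interpolation gives a lift $V=\partial+g(b,t)\partial_t$ tangent to all graphs $t=t_j(b)$.

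Suppose that the family has been continued over a neighborhood of $b$. On a large circle $|t|=R$, Cauchy's estimates give
\begin{equation}\label{cauchy}
\|V^kZ\|\le k!\,C^k\qquad(k\ge1).
\end{equation}
The constant $C$ is locally uniform on $B'$, since it involves only the given family near infinity. By Proposition \ref{max}, $\|V^kZ\|$ is subharmonic on the disc $|t|\le R$ minus the points $t_j(b)$. By Corollary \ref{tame} it is bounded near these points. So \eqref{cauchy} holds on the whole punctured disc.

Sum the Taylor series. Flowing along $V$ for a time less than $\epsilon_0/2C$ changes $Z$ by less than $\epsilon_0$ in norm, at every point of the disc. By (S1) the family continues over a ball about $b$ whose radius is locally uniform on $B'$. Hence it continues along every path in $B'$. The result is equivariant, because the fundamental group is generated by loops in one fiber and loops near infinity.

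Now apply the same maximum principle to the fields $\Delta\partial_{b_i}$ and $\Delta\partial_t$, which are defined over all of $B$. It gives $\|dZ\|\le C/|\Delta|$ over $B'$, with $C$ locally uniform on $B$. By (S3) and (S1), a germ near any point of $U$ extends across that point. By equivariance, all germs extend to the same neighborhood.
\end{proof}

\section{Affine Case}

Let $G\subset SL_n(\C)$ be a finite diagonal group and $\cD_G=D_0([\C^n/G])$. Index the coordinates by $v=0,\dots,d$. We write the character group $G^\vee$ additively. Let $\rho_v(g)=g_v$ be the character of the $v$-th coordinate function, and put $\rho_I=\sum_{v\in I}\rho_v$. The simple sheaves are the skyscrapers $S_\rho$, $\rho\in G^\vee$.

\subsection{The central charge}

For $a\in\mathbb Q^n$ put $g_a=\exp(-2\pi ia)$. The polytope of $[\C^n/G]$ is the simplex $Q$ with vertices $e_0,\dots,e_d$, and its lattice points are the $a\in Q$ with $g_a\in G$. Up to a common monomial factor, the mirror polynomial is
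$$f_t=\sum_vy_v-\sum_at_ay^a,$$
where $a$ runs over the lattice points other than the vertices. For small $t$ define
\begin{equation}\label{series}
Z_t(S_\rho)=\frac1{|G|}\sum_{k=(k_a)\ge0}\frac{(-t)^k}{k!}\,\frac{\rho(g_\mu)}{\prod_v\Gamma(1-\mu_v)},\qquad\mu=\sum_ak_aa .
\end{equation}
Since $Z_0(S_\rho)=1/|G|$, the standard heart gives a germ of stability conditions in which the $S_\rho$ have phases near $0$. We call it the \emph{orbifold germ}. Tensoring with $\rho$ corresponds to the symmetry $(\rho t)_a=\rho(g_a)t_a$.

Let $\alpha$ be an interior lattice point. The \emph{$\alpha$-line} is the line on which only $t_\alpha$ is nonzero. The function $\sum y_v/y^\alpha$ has a nondegenerate critical point at $y=\alpha$, with value $m_\alpha=\prod\alpha_v^{-\alpha_v}$. Its other critical points are the translates of this one by $G^\vee$. Let $\gamma(S_0)$ be its thimble over $[0,m_\alpha]$, and let $\gamma(S_\rho)$ be the translates, indexed compatibly with $t\mapsto\rho t$. This defines a flat map $\gamma:K_0(\cD_G)\to H_d(\T,H_{f_t})$.

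\begin{lemma}\label{periods}
(1) With a suitable orientation, $Z(E)=(2\pi i)^{-d}\int_{\gamma(E)}\Omega$.

(2) Suppose that the $g_a$ with $a$ interior generate $G$. Let $z$ be the critical value of $f_t/y^\alpha$ near $y=\alpha$. A counterclockwise turn of $z$ about $0$ replaces $\gamma$ and $Z$ by their composites with $\Tw_{S_0}^{-1}$.
\end{lemma}

\begin{proof}
(1) For $\kappa\in\mathbb R^n$ with $|\kappa|=\sum\kappa_v>1$, put $J(\kappa)=\int_{\gamma(S_0)}(\sum y_v)^{|\kappa|}y^{-\kappa}\,\Omega$. Stokes' theorem gives $|\kappa|J(\kappa-e_v)=\kappa_vJ(\kappa)$. Hence
$$J(\kappa)\prod_v\Gamma(1+\kappa_v)\big/\Gamma(1+|\kappa|)$$
is $\Z^n$-periodic. By Laplace's method and Stirling's formula, it tends to $(2\pi i)^d/|G|$ along $\kappa+p\alpha$ as $p\to\infty$. So it equals this constant.

For large $s$, the $k$-th $t$-derivative of $\int_{\gamma(S_0)}(f_t/y^\alpha)^s\Omega$ at $t=0$ is therefore
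$$(-1)^{|k|}\,\frac{(2\pi i)^d}{|G|}\,\frac{\Gamma(1+s)}{\prod_v\Gamma(1+s\alpha_v-\mu_v)} .$$
Continue analytically to $s=0$ and compare with \eqref{series}.

(2) By the Picard--Lefschetz formula, the turn adds to $\gamma(E)$ a multiple of $\gamma(S_0)$. To find the multiple we use only interior monomials. Apply the reflection formula to each $\Gamma$-factor in \eqref{series}, and use the Koszul resolution to compute $\chi$. This gives
$$Z_t(E)=Z_0(E)-(2\pi i)^{-n}\sum_\rho\chi(E,S_\rho)\int_{\mathbb R_{>0}^d}\log(f_{\rho t}/f_0)\,|\Omega| .$$
Take all $t_a>0$ and $z$ near $0$. Then only the term $\rho=0$ is singular. For $z<0$, let $v$ be the volume of $\{f_t<0\}\subset\mathbb R_{>0}^d$. The values of the integral at $\arg z=\pi$ and $\arg z=-\pi$ differ by $2\pi iv$. At $\arg z=-\pi$ we have $Z(S_0)=(2\pi i)^{-d}v$. So the turn adds $-\chi(E,S_0)Z(S_0)$ to $Z(E)$.
\end{proof}

\subsection{Light objects}

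Near the discriminant some $S_\rho$ have small mass. We need to move their central charges by amounts much larger than (S1) allows. Fix a set $L\subset G^\vee$ of one of two kinds.
\begin{itemize}
\item[(A)] $\rho+\rho_I\notin L$ for all $\rho\in L$ and all proper nonempty $I\subset\{0,\dots,d\}$.
\item[(B)] $n\ge3$ and $L=\{0,\tau\}$, where $\tau=\rho_d$ has order two and $\rho_I\notin L$ for all proper nonempty $I\subset\{0,\dots,d-1\}$.
\end{itemize}
In both cases the $S_\rho$ with $\rho\in L$ are spherical. In case (A) they are mutually orthogonal. In case (B), $\Ext^*(S_0,S_\tau)$ is one-dimensional in degrees $1$ and $n-1$ and zero otherwise. Let $\cN$ be the subcategory that these objects generate.

Let $V_\rho(E)$ be the $\rho$-isotypic part of $R\Gamma(\C^n,E)$. For $E$ semistable of phase $\phi$ put
$$h(E)=\sum_{\rho\notin L}\sum_je^{|j+\phi|}\dim H^jV_\rho(E).$$
Thus $h(E)=0$ if $E\in\cN$, and $h(E)\ge1$ otherwise. We say that $\sigma$ satisfies $(H_C)$ if $h(E)\le C|Z(E)|$ for all stable $E$. Objects outside $\cN$ then have mass at least $1/C$.

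\begin{lemma}\label{tree}
Along a compact path, suppose that $|\dot Z(E)|\le v\,|Z(E)|$ for all stable $E\notin\cN$. If $(H_C)$ holds at the start, then $(H_{C'})$ holds at the end with $C'=C\exp(2\int v)$.
\end{lemma}

\begin{proof}
Follow a stable object $E\notin\cN$ backwards. While it is stable, $\log(h/|Z|)$ changes at rate at most $2v$. When it becomes strictly semistable, replace it by a factor for which $h/|Z|$ is at least as large. Each replacement lowers the mass by a definite amount, and between replacements the mass grows at a bounded exponential rate. So there are finitely many replacements.
\end{proof}

In particular, every stability condition connected to the orbifold germ satisfies some $(H_C)$, and paths of bounded distortion change $C$ by a bounded factor.

In case (B) put $\zeta=Z(S_0)/Z(S_0\oplus S_\tau)$. Let $\Pi^+$ be the surface obtained from the closed upper half-plane, minus $\{0,1\}$, by attaching the two sectors
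$$\pi\le\arg\zeta\le(n-1)\pi/2,\qquad\pi\le-\arg(1-\zeta)\le(n-1)\pi/2 .$$
Let $\Pi$ be $\Pi^+$ glued to its complex conjugate along the interval $(0,1)$.

Suppose that the $S_\rho$ with $\rho\in L$ are $\sigma_0$-stable, with a common central charge and a common phase in $[-n,n]$. A path of central charges starting at that of $\sigma_0$ is \emph{admissible} under the following conditions. In case (A), the $Z(S_\rho)$ with $\rho\in L$ stay nonzero and their phases stay in $[-n,n]$. In case (B), $Z(S_0\oplus S_\tau)$ is constant and $\zeta$ lifts to a path in $\Pi$.

\begin{prop}\label{light}
Given $C_0$, there are $\delta>0$ and $C$ with the following property. Suppose that $\sigma_0$ satisfies $(H_{C_0})$ and that $|Z(S_\rho)|\le\delta$ for $\rho\in L$. Then every admissible path of length at most $\delta$, in a fixed norm $|\cdot|$ on $\Hom(\Lambda,\C)$, lifts. The lift satisfies $(H_{2C_0})$, and every stable $E$ that is not a shift of one of these $S_\rho$ satisfies
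\begin{equation}\label{heavy}
|s(E)|\le C\,|s|\,|Z(E)| .
\end{equation}
Here $s$ is arbitrary in case (A), and $s(S_0\oplus S_\tau)=0$ in case (B).
\end{prop}

\begin{proof}
Work on an interval on which the lift exists and satisfies $(H_{3C_0})$. For small $\delta$, every object of mass $O(\delta)$ then has all its factors in $\cN$.

\emph{Step 1: stable objects in $\cN$.} Suppose that the simple objects of a finite length heart of $\cN$ are stable, of mass $O(\delta)$, with phases in an interval of length less than $1$. They remain stable as long as the phase condition holds. Indeed, the factors of a strictly semistable one would lie in $\cN$, hence in that heart. In case (A), applying this to suitable shifts shows that all $S_\rho$ with $\rho\in L$ stay stable.

In case (B), we may assume by symmetry that $\zeta$ lies in the upper half-plane or in the sector at $0$. Put $\theta=\arg\zeta/\pi$, so that $\theta\le(n-1)/2\le n-2$. For $\theta<1$ both $S_0$ and $S_\tau$ are stable. For $0<\theta<1$, so is the nonsplit extension
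$$S_\tau\longrightarrow M\longrightarrow S_0 .$$
The space $\Ext^*(S_0,M)$ lies in degrees $n-1$ and $n$. So repeated simple tilts at $S_0$ give hearts with simple objects $S_0[-k]$ and $M$, for $1\le k\le n-2$. Hence $S_0$ and $M$ stay stable for $\theta\ge1$, and $S_\tau$ then has factors $S_0[-1]$ and $M$.

\emph{Step 2: multiplicities.} In case (A) put $K_\rho=V_\rho(E)$, $\rho'=\rho$ and $k=n$. In case (B) put $\rho'=\rho+\tau$ and $k=n-1$, and let $K_\rho$ be the fiber of the map $V_\rho(E)\to V_{\rho'}(E)$ given by the last coordinate. For $\rho\in L$, the Koszul resolution filters $R\Hom(S_\rho,E)$ with subcomplex $K_{\rho'}[-k]$ and quotient $K_\rho$. The intermediate pieces are bounded shifts of complexes $V_\nu(E)$ with $\nu\notin L$. Writing $\kappa^j_\rho=\dim H^jK_\rho$, we get
\begin{align}
\kappa_\rho^j&\le\dim\Ext^j(S_\rho,E)+\kappa_{\rho'}^{j+1-k}+\eta_j,\label{down}\\
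\kappa_{\rho'}^j&\le\dim\Ext^{j+k}(S_\rho,E)+\kappa_\rho^{j+k-1}+\eta_j,\label{up}
\end{align}
where $\sum_j(1+|j+\phi|)\eta_j\le Ch(E)$.

Let $E$ be stable of phase $\phi$, and let $S$ be a stable object of which $E$ is not a shift. By Serre duality, $\Ext^*(S,E)$ lies in degrees $[a,a+n-1]$, where $a=a(S)=\lfloor\phi(S)-\phi\rfloor+1$.

In case (A), iterate \eqref{down} for $j<a(S_\rho)$ and \eqref{up} for $j\ge a(S_\rho)$. This gives $\sum_j\kappa^j_\rho\le Ch(E)$.

In case (B) we claim that $\chi(K_0)=-\chi(K_\tau)$ is $O(h(E))$. This is clear for shifts of $M$, so we exclude them. Suppose that $\Ext^*(S_\rho,E)$ lies in degrees $[a_\rho,b_\rho+n-1]$, with $|a_0-a_\tau|\le n-2$ and $|b_0-b_\tau|\le n-2$. Iterate \eqref{down} and \eqref{up}. Apart from cohomology of total dimension $O(h(E))$, we find that $K_0$ lies in degrees $[a_0,b_\tau]$ and $K_\tau$ lies in degrees $[a_\tau,b_0]$.

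If $\theta<1$, take $a_\rho=b_\rho=a(S_\rho)$. Either one of the two ranges is empty, or both consist of the same single degree. In either event the claim follows, because the two Euler characteristics are opposite. If $\theta\ge1$, take $a_0=b_0=a(S_0)$, $a_\tau=a(M)$ and $b_\tau=a_0-1$. The range for $K_0$ is then empty.

\emph{Step 3: conclusion.} Step 2 gives $|s(E)|\le C|s|h(E)$ for the functionals in the statement, which proves \eqref{heavy}. Take $s=\dot Z$ and apply Lemma \ref{tree}. For small $\delta$, this improves $(H_{3C_0})$ to $(H_{2C_0})$. The estimate \eqref{heavy} also bounds the distortion of the given path, since only the $S_\rho$ are excluded from it. So the lift exists on the whole path.
\end{proof}

The next lemma identifies the local monodromy.

\begin{lemma}\label{rotate}
Let $S$ be spherical. Let $\sigma_{r,\theta}$, for $0<r\le r_0$ and $\theta_0\le\theta\le\theta_1=\theta_0+n-1$, be a continuous family with central charges
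$$Z_{r,\theta}=Z^\flat+re^{i\pi\theta}\nu_\theta,\qquad Z^\flat(S)=0,\quad\nu_\theta(S)=1,$$
where $\nu_\theta$ is smooth in $\theta$. Suppose that $S$ is stable of phase $\theta$, that all stable objects other than its shifts satisfy $\|E\|\le C|Z(E)|$, and that $Z_{r,\theta_1}=Z_{r,\theta_0}\circ\Tw_S^{-1}$. Then $\sigma_{r,\theta_1}=\Tw_S\,\sigma_{r,\theta_0}$.
\end{lemma}

\begin{proof}
By (S3), each object has bounded mass throughout the family, and phases move by at most $Cr$ as the radius decreases from $r$ to $0$. Choose $\psi\notin\theta_0+\Z$ such that no nonzero value of $Z^\flat$ on $\Lambda$ lies on $e^{i\pi\psi}\mathbb R$.

For a fixed object $E$, the factors other than shifts of $S$ lie in finitely many classes. For small $r$, none of them has phase in $\psi+\Z$. So for $\theta\notin\psi+\Z$, the truncations of $E$ at the phases $\psi+\Z$ stabilize as $r\to0$, and define a bounded t-structure $\mathfrak t_\theta$. On its heart, $\operatorname{Im}(e^{-i\pi\psi}Z^\flat)$ is nonnegative and vanishes only on sums of one shift of $S$. These sums thus form a Serre subcategory, and $\mathfrak t_\theta$ descends to $\cD/\langle S\rangle$. As $\theta$ varies, the truncations of $E$ change only by objects of $\langle S\rangle$.

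It follows that $\mathfrak t_{\theta_1}$ and $\Tw_S\mathfrak t_{\theta_0}$ agree on $\cD/\langle S\rangle$. They also agree on $\langle S\rangle$. Hence they are equal: for an object of one heart, the cohomology objects in nonzero degrees for the other lie in $\langle S\rangle$, and an extreme one would give a nonzero morphism of negative degree.

This holds for a dense set of $\psi$. So the slicings of $\sigma_{r,\theta_1}$ and $\Tw_S\sigma_{r,\theta_0}$ have distance at most $2Cr$, and (S2) applies.
\end{proof}

\subsection{Induction on the dimension}

Put $a_0=e_0$ and $a_j=(a_{j-1}+e_j)/2$. Let $G_d$ be the group generated by $g_{a_d}$. It is cyclic of order $2^d$, with weights $(1,1,2,\dots,2^{d-1})$. We use the monomials $a_1,\dots,a_d$, with coefficients $t_1,\dots,t_d$. The $a_d$-line meets the discriminant transversally at the $2^d$ translates of $m_d:=m_{a_d}$.

\begin{prop}\label{tower}
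For each $d\ge1$ there is $\epsilon>0$ such that the orbifold germ of $\cD_{G_d}$ extends to an equivariant family over the nondegenerate part of
$$\{|t_1|,\dots,|t_{d-1}|<\epsilon\}\times\C .$$
On the $a_d$-line the monodromy about $m_d$ is $\Tw_{S_0}$. For real $t_d$ just below $m_d$, the object $S_0$ is stable and $(H_C)$ holds for $L=\{0\}$, with $C$ independent of $t_d$.
\end{prop}

We first record what this implies at infinity.

\begin{lemma}\label{growth}
If Proposition \ref{tower} holds for $d$, then $\|t_d\partial_{t_d}Z\|=O(1/\log|t_d|)$ on the $a_d$-line as $t_d\to\infty$.
\end{lemma}

\begin{proof}
Put $\vartheta=t_d\partial_{t_d}$. Since $a_1+\dots+a_{d-1}+2a_d=e_0+\dots+e_d$, the series \eqref{series} satisfies
$$\Big(\prod_v(a_d)_v\Big)\vartheta^nZ=t_d^{-2}\,\vartheta(\vartheta-1)\,\partial_{t_1}\cdots\partial_{t_{d-1}}Z$$
on this line. By Corollary \ref{tame} at $t_d=\infty$, the right side has norm $O(|t_d|^{-2})$. Apply \eqref{LK} in the variable $\log t_d$, on a disc of radius $\frac12\log|t_d|$.
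\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
For $d=1$ we have $Z(S_0)=\pi^{-1}\arccos(t_1/2)$, and the two simple objects have total charge $1$. The family and its monodromy are given by the description of stability conditions for the $A_1$ singularity \cite{Bri09b}. On the interval $(-2,2)$ the stable objects are the shifts of the simple ones, so $(H_C)$ holds.

Assume the statement for $d-1$. Write $t'=(t_1,\dots,t_{d-2})$, $t=t_{d-1}$ and $w=t_d$. After division by $y^{a_{d-1}}$, the polynomial is
$$g-t+u^2-wu,$$
where $g-t$ is the previous polynomial and $u$ is a new torus coordinate. For small $t'$, it is degenerate exactly when $t$ or $t+w^2/4$ is a critical value of $g$. We apply Theorem \ref{hartogs} to the lines in the direction $t$, with parameters $(t',w)$.

\emph{Step 1: the slice $w=0$.} The group $G_{d-1}$ has index two in $G_d$. Let $\Phi:\cD_{G_d}\to\cD_{G_{d-1}}$ forget the last coordinate and restrict the group. By \eqref{series}, the new central charge at $w=0$ is half the old one composed with $\Phi$. The old family is fixed by $G_d/G_{d-1}$, because its orbifold germ is. So (S4) induces a family over $\{w=0\}$. It is equivariant, since the old monodromy is generated by twists whose kernels are torus-equivariant and therefore lift.

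\emph{Step 2: infinity.} By Lemma \ref{growth}, Corollary \ref{tame} and (S3), the support constant of the induced family grows at most like a power of $\log|t|$ in the sector $|\arg t|\le\pi$. By (P2), switching on a bounded $w$ changes $Z$ by $O(|t|^{-c})$ for some $c>0$. So (S1) extends the family equivariantly to a region $|t|>R(w)$, for all $w\in\C$.

\emph{Step 3: the singular points.} Let $m(t')$ be the critical value of $g$ near $m_{d-1}$, and put $s=m(t')-t$. We extend the family to all small $(s,w)$ with $s(s-w^2/4)\ne0$. The other critical values then follow by symmetry.

The set $L=\{0,\tau\}$ of characters trivial on $G_{d-1}$ is of kind (B). By the inductive hypothesis, Corollary \ref{tame} and Lemma \ref{tree}, the old family satisfies a uniform $(H_C)$ for small $s$ and $t'$ with $|\arg s|\le\pi$. The old $S_0$ is stable there, by Step 1 of Proposition \ref{light}. So the induced stability conditions at $(s,0)$ satisfy the hypotheses of that proposition, uniformly in $s$.

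For each $s$, Proposition \ref{light} gives stability conditions for all central charges within a fixed small distance of $Z_{s,0}$ that have the same value on $S_0\oplus S_\tau$, together with a lift of $\zeta$ to $\Pi$. This set is simply connected through short paths, so they form a single family. The angle of $\Pi$ at $0$ is $(n-1)\pi$. For fixed $s$, \eqref{heavy} and the constancy of $Z(S_0\oplus S_\tau)$ give the hypothesis of Lemma \ref{rotate} near $\zeta=0$. So the stability conditions on the two boundary rays at $0$ differ by $\Tw_{S_0}$, first near $0$ and then everywhere by continuation. The same holds at $1$ with $\Tw_{S_\tau}$. After shrinking the distance, the family therefore extends equivariantly to the four adjacent copies of $\Pi$.

It remains to check that the periods stay in this region. By \eqref{series}, $Z(S_0\oplus S_\tau)$ is independent of $w$, and $w\mapsto-w$ exchanges the two summands. By Lemma \ref{periods}, $Z(S_0)$ is the thimble period along the real arc
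\begin{equation}\label{arc}
t'=0,\qquad s=w^2/4,\qquad0<w\le m_d,
\end{equation}
which ends on the $a_d$-line and meets no other branch of the discriminant. Differentiating in $w$ turns $du/u$ into $du$. After translating $u$ by $w/2$, we see that $\partial_wZ(S_0)$ depends on $(s,w)$ only through $z=s-w^2/4$. By (P1) it equals $z^{(n-3)/2}e(z)$ with $e$ a unit. With $x=w/2\sqrt s$ we obtain
$$\zeta=\frac{\int_x^1(1-y^2)^{(n-3)/2}\,e(s-sy^2)\,dy}{\int_{-1}^1(1-y^2)^{(n-3)/2}\,e(s-sy^2)\,dy}.$$
If $e$ is replaced by a constant, this is the Schwarz--Christoffel map $\zeta_0$ from the plane slit along $(-\infty,-1]\cup[1,\infty)$ onto $\Pi$. Along the segment from $x$ to $1$, the integral of $|1-y^2|^{(n-3)/2}$ is at most $C|\zeta_0(x)|$, because the two have the same order at $1$ and at $\infty$, and $\zeta_0$ has no other zero. Hence $\zeta/\zeta_0$, and likewise $(1-\zeta)/(1-\zeta_0)$, are uniformly close to $1$ for small $(s,w)$. So the slit $w$-disc maps into $\Pi$ and its four neighbors.

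For any $E$, the same translation shows that $\partial_wZ(E)$ is a period on a nodal degeneration of positive dimension with parameter $z$. It is therefore $O(1+|\log z|)$, and $|Z_{s,w}-Z_{s,0}|$ is uniformly small. This gives the family on the slit disc. By Lemma \ref{periods}(2) it glues across the slits by the two twists. The loop of $s$ at $w=0$ is equivariant by Step 1.

\emph{Step 4: conclusion.} On the remaining compact part of the $t$-line, (S1) extends the family to small $w$. Theorem \ref{hartogs} now extends it to all $w$. Restricting to small $t$ gives the required family.

Fix a small $s>0$ and let $w$ increase to $2\sqrt s$. All stable objects other than the shifts of $S_0$ satisfy $\|E\|\le C|Z(E)|$ there. So Lemma \ref{tree} gives a uniform $(H_C)$ for $L=\{0\}$. By Corollary \ref{tame}, moving parallel to the arc \eqref{arc} at fixed small $z$ has distortion bounded independently of $z$. This carries $(H_C)$, the stability of $S_0$ and the monodromy $\Tw_{S_0}$ to the $a_d$-line.
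\end{proof}

\subsection{All interior monomials}

Let $B_G$ be the affine space of polynomials $f_t$ with $t_a=0$ for $a\in\partial Q$, and let $\Delta\subset B_G$ be the discriminant.

\begin{thm}\label{affine}
Suppose that $G\supset G_d$ and that the $g_a$ with $a$ interior generate $G$. Then the orbifold germ extends to an equivariant family over $B_G\setminus\Delta$. The map $\gamma$ intertwines the monodromy autoequivalences with the monodromy on homology.
\end{thm}

\begin{proof}
Restriction to $G_d$ induces an equivariant family on the $a_d$-line, as in Step 1 above. It extends to a neighborhood of infinity in every parallel line, as in Step 2.

At the point $m_d$, the nodes of the hypersurface are indexed by $L=(G/G_d)^\vee$, which is of kind (A). Let $z_\rho$ be their critical values. By Lemma \ref{periods} and (P1), $Z(S_\rho)$ is $z_\rho^{d/2}$ times a unit, and $Z$ has a limit at this point within the region $|\arg z_\rho|\le\pi$. By Proposition \ref{tower}, the induced family satisfies the hypotheses of Proposition \ref{light} uniformly on the real ray. That proposition gives a family on the simply connected set of central charges near the limit, equipped with phases in $[-n,n]$ for the $S_\rho$, $\rho\in L$. We pull it back by the period map. By Lemmas \ref{rotate} and \ref{periods}(2), it glues across the cuts by the commuting twists $\Tw_{S_\rho}$.

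By symmetry and (S1), we obtain an equivariant family on all nearby parallel lines, and Theorem \ref{hartogs} applies. The meridians in such a line generate $\pi_1(B_G\setminus\Delta)$, so Lemma \ref{periods}(2) gives the last assertion.
\end{proof}

\begin{cor}\label{allG}
For every finite diagonal $G\subset SL_n(\C)$, the orbifold germ extends to a family over $B_G\setminus\Delta$.
\end{cor}

\begin{proof}
Choose $G'\supset G$ as in Theorem \ref{affine}. Over $B_G\subset B_{G'}$, the family for $G'$ is fixed by $(G'/G)^\vee$, since its germ is. Apply (S4) to the induction functor $\cD_G\to\cD_{G'}$, which preserves the central charge \eqref{series}.
\end{proof}

\section{General Case}

Let $Q\subset\mathbb R^d$ be $\ell$ times the fan polytope of $\mathbb P^d$, where $\ell$ is a large multiple of $2^d$. Then $P$ lies in the interior of $Q$, the origin is the barycenter $\beta$ of $Q$, and the corresponding group $G$ satisfies the hypotheses of Theorem \ref{affine}. Write $\cD=\cD_G$ and $B=B_G$. We regard points of $B$ as Laurent polynomials in $z$, and we allow arbitrary nonzero vertex coefficients by rescaling with $\C^*\times\T$.

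\subsection{Vanishing objects}

\begin{prop}\label{vanishing}
(1) Let $f\in\Delta$ have a single node, and fix a sheet of the family near $f$. There is a spherical object $F$, unique up to shift, that is stable near $f$ and whose mass tends to $0$. The masses of the other stable objects are bounded below. The class $\gamma(F)$ is the thimble up to sign, and the local monodromy is $\Tw_F$.

(2) Let $f\in B\setminus\Delta$ be Morse, and choose a distinguished system of paths in the line $\{f-t\}$. The resulting objects $F_i$ generate $\cD$, and up to shifts their endomorphism algebra is $\cA_f\oplus\cA_f^\vee[-n]$.
\end{prop}

\begin{proof}
(1) For large $\ell$, the pairs consisting of a polynomial in $B$ and a singular zero form an affine bundle over $\T$. So $\Delta$ is irreducible, and its one-nodal locus is connected. The proof of Theorem \ref{affine} gives a point where the assertion holds with $F=S_0$.

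By Corollary \ref{tame}, moving parallel to $\Delta$ has bounded distortion. So the mass of $F$ still tends to zero, and objects outside $\langle F\rangle$ still have mass bounded below. Every indecomposable object of $\langle F\rangle$ other than a shift of $F$ has negative self-extensions \cite{KYZ09}, and so cannot be stable. Hence $F$ stays stable. The remaining assertions follow by continuation, and equivariance gives them on every sheet.

(2) By (1), Hurwitz moves act on the $F_i$ by spherical twists. By (F1), it suffices to check one polynomial and one system of paths. We take a perturbation of $f_0=\sum_vz^v$, with radial paths.

Futaki--Ueda \cite{FU14} computed $\cA_{f_0}$ for these paths, equivariantly for covers of the torus. It is the directed subcategory on the $S_\rho$, ordered by the restriction of $\rho$ to the scalars in $G$, with translation of vanishing cycles corresponding to tensoring with characters. The full endomorphism algebra of the $S_\rho$ is its trivial extension, by (F3). So we must show that the objects $F_i$ are the $S_\rho$.

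Let $U\subset B$ be the convex domain where $\sum|t_a|y^a<\sum y_v$ for all positive $y$. At a singular zero we have $y_v=\sum_aa_vt_ay^a$ for every $v$. Taking absolute values and summing shows that $U$ avoids $\Delta$. It also shows that a boundary point with all $t_a>0$ has a single singular zero, which is positive. This zero is a node by convexity. Such boundary points form a connected set. Near the $a_d$-line their vanishing object, as seen from $U$, is $S_0$. So it is $S_0$ at all of them, and the translates of this set give the other $S_\rho$.

Now consider a small ball about a point where the $\beta$-line meets $\Delta$. In this ball, $\Delta$ is a union of smooth branches, one for each node. Each branch can be reached from $U$, and has the corresponding $S_\rho$ as its vanishing object. These objects are mutually orthogonal. Any three branches have independent differentials, because the interior monomials separate any three points of $\T$. By the theorem of L\^e--Saito \cite{LS84}, a hypersurface germ with normal crossings in codimension one has abelian local fundamental group. So the local group is generated by these meridians, whose twists fix each of these $S_\rho$ up to shift. Every path in the ball to a given branch therefore gives the same object.

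Finally, $S_{\rho_v}$ vanishes at $e^{2\pi i/n}m_\beta$, and $\Ext^1(S_0,S_{\rho_v})\ne0$. So the order in which Hurwitz moves read $(F,F')\mapsto(\Tw_FF',F)$ is the order of the directed category above.
\end{proof}

\subsection{Degeneration to the smaller polytope}

Choose general positive integers $w_v$, indexed by the vertices of $Q$. For $f\in\cM_P$ put
$$f_q=f+\sum_vq^{w_v}z^v .$$
The heights $0$ on $P$ and $w_v$ at $v$ subdivide $Q$ into $P$ and iterated pyramids over proper, possibly empty, faces of $P$. The polynomial on each cell is nondegenerate. So by (P2), $f_q$ is nondegenerate for small $q\ne0$, locally uniformly in $f$.

Fix a Morse polynomial $f\in\cM_P$ as base point, and a sheet of the family. By (P2), the critical points of $f_q$ with bounded critical value are those converging to critical points of $f$. Choose paths to their values, and let $F_1,\dots,F_r$ be the vanishing objects. If several values coincide, we perturb within $B$. The corresponding vanishing cycles are disjoint, so their objects are orthogonal and their order does not matter.

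These vanishing cycles lie in a fixed compact part of the fiber and converge to those of $f$. By (F1) and Proposition \ref{vanishing}, the $F_i$ generate a subcategory
$$\cC\cong\cC_f\cong D_0(\cX)$$
of $\cD$. The map $\gamma$ identifies $K_0(\cC)$ with $H_d(\T,H_f;\Z)$. On this lattice, the central charge converges to the periods of $f$ as $q\to0$.

\begin{lemma}\label{estimates}
(1) On compact subsets of $\widetilde\cM_P$, and for small $q>0$, the derivatives of $Z$ in the coefficients of $f$ have uniformly bounded norm. Moreover $\|E\|\le Cm(E)$ uniformly for $E\in\cC$.

(2) We have $\|q\partial_qZ\|\to0$ as $q\to0$. For small rational $\kappa>0$, we also have $\|t\partial_tZ\|\to0$ at the polynomials $f_q-t$ with $|t|$ comparable to $|q|^{-\kappa}$.
\end{lemma}

\begin{proof}
Theorem \ref{affine} also applies to any finer lattice, with group $G'$. Its family restricts over $B$ to the one induced from $G$. So induction from $G$ to $G'$ preserves semistability and central charges, and on cycles it is the preimage under the covering of tori. Corollary \ref{tame} therefore bounds the derivatives of $Z$ in all rescaled coefficients $x_a$ of (P2), including those at rational interior points $a$.

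(1) The first assertion follows at once. Differentiating $k$ times in the direction of the rational point $a/k$ gives the integral of $z^a\Omega/f_q^k$. By (P3), $Z$ and finitely many of these functionals converge to a spanning set of the dual of $K_0(\cC)$. This gives the second assertion.

(2) In both cases we are in the situation of (P2). In the second case $P$ is further subdivided into cones from the origin. Call $a$ \emph{marked} if $x_a$ does not tend to $0$, and put $D_a=c_a\partial_{c_a}$. The vector field in question has the form $V=\sum w'_aD_a$, where $w'$ is affine on the marked points of each cell. Torus invariance gives $\sum\lambda(a)D_aZ=0$ for every affine function $\lambda$.

Let $I$ be a set of marked points contained in a cell, and put $D_I=\prod_{a\in I}D_a$. Subtract from $w'$ an affine function that agrees with it on the marked points of the smallest such cell. This writes $VD_IZ$ as a combination of terms $D_aD_IZ$, with $a$ unmarked or outside that cell. Iterating, we write $V^{d+2}Z$ as a combination of terms $V^jD_IZ$ in which either $I$ contains an unmarked point, or $I$ lies in no cell.

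Terms of the first kind tend to $0$ in norm, since $D_a=x_a\partial_{x_a}$. For the second kind, let $k=|I|$ and let $b$ be the barycenter of $I$. It is interior to $Q$, because the proper faces of $Q$ are cells. By (P3),
$$D_IZ=\Big(\prod_{a\in I}x_a\Big)\,q^{\sum_Iw(a)-kw(b)}\,\partial_{x_b}^kZ,$$
and the exponent is positive by convexity. So $\|V^{d+2}Z\|\to0$.

The flow of $V$ acts on each cell by rescaling, and so preserves nondegeneracy. The convergence is thus uniform on flow discs of any fixed radius, and \eqref{LK} gives $\|VZ\|\to0$.
\end{proof}

\begin{lemma}\label{bounded}
Each object of $\cC$ has bounded mass and bounded phases as $q\to0$.
\end{lemma}

\begin{proof}
It suffices to treat $F=F_i$. The functions $\log m(F)$, $\phi^+(F)$ and $-\phi^-(F)$ are subharmonic. Indeed, at a given point let $A_j$ be the HN factors of $F$. Nearby, $\log m(F)\ge\log\sum|Z(A_j)|$, with equality at the point. Similarly, an extreme stable factor gives a harmonic minorant for $\pm\phi^\pm(F)$.

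A loop of $q$ can be slid along the vanishing path to a loop parallel to $\Delta$. So its monodromy fixes $F$ up to shift. The shift is zero, because phases move by $o(1)$ along the loop, by Lemma \ref{estimates}(2). The three functions are therefore single-valued in $q$. By the same lemma they are $o(\log1/|q|)$, and so they are bounded above.
\end{proof}

\subsection{Separating the subcategory}

By Serre duality, the left and right orthogonals of $\cC$ in $\cD$ coincide. So the direct sums of an object of $\cC$ and an object of $\cC^\perp$ form a triangulated subcategory $\cG$.

\begin{prop}\label{separate}
At $f_q$, the least mass of an object outside $\cG$ tends to infinity as $q\to0$.
\end{prop}

\begin{proof}
Let $\mu_q(t)$ be this least mass at $f_q-t$, for $|t|\le2q^{-\kappa}$. For small $\kappa$, this disc contains only the bounded critical values. The monodromy is generated by the $\Tw_{F_i}$, which preserve $\cG$. So $\mu_q$ is single-valued. The minimum is attained by a stable object, which stays stable nearby. Hence $-\log\mu_q$ is subharmonic. By Proposition \ref{vanishing}(1), it extends subharmonically across the critical values; if some of them coincide, take a limit of perturbed lines.

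By Lemma \ref{estimates}(2), the oscillation of $\log\mu_q$ on the circle $|t|=q^{-\kappa}$ tends to $0$. So does its flux through that circle, which is its total Riesz mass. By the Riesz decomposition, $\log\mu_q$ minus a suitable constant tends to $0$ in $L^1_{\mathrm{loc}}(\C)$. By Lemma \ref{estimates}(1) it is uniformly Lipschitz on compact sets avoiding the critical values of $f$. On such sets we conclude that
\begin{equation}\label{liouville}
\mu_q(t)/\mu_q(0)\longrightarrow1\quad\text{uniformly.}
\end{equation}

Suppose that $\mu_q(0)$ stays bounded along a sequence $q\to0$. Let $A\notin\cG$ be a stable object of least mass at $t=0$. Since $A\notin\cC^\perp$, we have $\Ext^j(F_i,A)\ne0$ for some $i$ and $j$. Passing to a subsequence, we may fix $i$. Take a loop that follows the $i$-th path, turns $k$ times about its endpoint, and returns. Let $\mu_*$ be the minimum of $\mu_q$ on a fixed compact neighborhood of the loop.

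We follow $A$ along the loop. Whenever it becomes strictly semistable, we replace it by a factor outside $\cG$. As in Lemma \ref{tree}, this happens finitely often. For the current object $A'$, put $\eta=\log(|Z(A')|/\mu_*)$.

On a disc about the current point, of radius independent of $q$, the factors of $A'$ have phases in an interval of length less than $1/2$. At least one of them lies outside $\cG$. So $|Z(A')|\ge\mu_*$ on that disc, and Harnack's inequality gives
$$|\partial_t\log Z(A')|\le C\eta .$$
Initially $\eta=o(1)$ by \eqref{liouville}, and replacements decrease $\eta$. By Gronwall's inequality, $\eta=o(1)$ along the whole loop, and the phase of $A'$ changes by $o(1)$.

The discarded factors have mass $o(\mu_*)$, so they lie in $\cG$. Since $\mu_*$ is bounded, Lemma \ref{estimates}(1) shows that they do not lie in $\cC$. Being stable, they lie in $\cC^\perp$. Hence $\Ext^j(F_i,A')\ne0$ throughout. By Serre duality this requires
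$$\phi^-(F_i)\le\phi(A')+j\le\phi^+(F_i)+n .$$
But the loop increases $\phi^\pm(F_i)$ by $k(n-1)$, and their difference is bounded by Lemma \ref{bounded}. For large $k$ this is a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{estimates}(1) and (S3), Lemma \ref{bounded} and Proposition \ref{separate} hold uniformly on compact subsets of $\widetilde\cM_P$. For $f\in\widetilde\cM_P$ define
$$\mathcal P_f(\phi)=\{E\in\cC:\ \phi^\pm_{f_q}(E)\to\phi\text{ as }q\to0^+\}\cup\{0\}.$$
These subcategories inherit the shift and vanishing axioms. We check that HN filtrations exist.

Let $E\in\cC$. Its mass is bounded, so for small $q$ each of its factors lies in $\cC$ or in $\cC^\perp$. Projecting the filtration to $\cC^\perp$ gives a filtration of the zero object by stable objects of nonincreasing phase. So all factors lie in $\cC$. By Lemma \ref{estimates}(1) they belong to finitely many classes, whose central charges converge to nonzero limits. Their phases therefore cluster at a discrete set of values.

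For a phase between two of these values, the truncation of $E$ is locally constant in small $q$, hence constant. These truncations form an HN filtration for $\mathcal P_f$. For $E\in\mathcal P_f(\phi)$ we have
$$Z_f(E)=e^{i\pi\phi}\lim_{q\to0}m_{f_q}(E).$$
By Lemma \ref{estimates}(1), the limit is positive and the support property holds. So $\sigma_f=(Z_f,\mathcal P_f)$ is a stability condition on $\cC\cong D_0(\cX)$. The same lemma shows that the slicing is locally Lipschitz in $f$. Hence $\sigma$ is continuous, and therefore holomorphic.

Given a loop in $\cM_P$, the corresponding loop of polynomials $f_q$ acts by an autoequivalence $\Phi$ of $\cD$, independent of small $q$. It carries the chosen paths to another distinguished system for the bounded critical values. So the $\Phi F_i$ are obtained from the $F_i$ by twists and shifts, and $\Phi\cC=\cC$. Passing to the limit gives the equivariance of $\sigma$.

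Finally, the derivative of $Z$ in the direction of a polynomial $g$ is given by the integrals of $\mathrm{Res}(g\Omega/f)$ over the boundaries $\partial\gamma$. It vanishes exactly when the class of this form comes from $H^{d-1}(\T)$. Logarithmic forms inject into cohomology, and the classes from $\T$ correspond to $g=z_j\partial_{z_j}f$. So the kernel of $d\sigma$ is spanned by $f$ and the $z_j\partial_{z_j}f$.
\end{proof}

\end{document}
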